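\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\drr}{drr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\End}{End}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Cpct}{\mathcal{K}}
\newcommand{\ca}{$C^*$-algebra}

\numberwithin{equation}{section}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prp}[lma]{Proposition}
\newtheorem{thmIntro}{Theorem}
\renewcommand{\thethmIntro}{\Alph{thmIntro}}

\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{qst}[lma]{Question}
\newtheorem{exa}[lma]{Example}

\title{Real rank of Villadsen algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

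\subjclass[2020]{Primary 46L05, 46L85; Secondary 46L35, 46M20, 55R25}

\begin{document}

\begin{abstract}
We show that Villadsen's simple AH-algebra of stable rank $n+1$ has real rank~$n$.
This decides between the two values left open in his 1999 paper, and it shows that every number in $\{0,1,\ldots,\infty\}$ is the real rank of a simple, separable, unital, nuclear \ca.

More generally, we prove that a simple, unital limit of noncommutative cell complexes with dimension-rank ratio at most $2n$ has real rank at most~$n$, for every $n\geq1$.
We also compute the real rank and the stable rank of all unital algebras that are stably isomorphic to these examples.
\end{abstract}

\maketitle

%==========================================================================================
\section{Introduction}

The stable rank of Rieffel \cite{Rie83} and the real rank of Brown and Pedersen \cite{BroPed91} extend covering dimension from compact spaces to \ca{s}.
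For the algebra of $k$-by-$k$ matrices over a compact, metrizable space $X$, they are given by
\begin{equation}
\label{eq:Homogeneous}
\sr\big(C(X,M_k)\big)=\left\lceil\frac{\lfloor\dim(X)/2\rfloor}{k}\right\rceil+1,
\qquad
\rr\big(C(X,M_k)\big)=\left\lceil\frac{\dim(X)}{2k-1}\right\rceil.
\end{equation}
The first formula is from \cite{Rie83}, and the second is due to Beggs and Evans \cite{BegEva91}.
Both remain valid for $k$-homogeneous algebras with spectrum $X$; see \cite{Nis87,Bro16}.

Neither rank increases in inductive limits, but either can drop, and this is typical when the limit is simple.
D\u{a}d\u{a}rlat, Nagy, N\'emethi and Pasnicu \cite{DNNP92} and Blackadar, D\u{a}d\u{a}rlat and R{\o}rdam \cite{BDR91} showed that simple limits with bounded or slow dimension growth have stable rank one, and therefore real rank at most one.

The first simple, stably finite \ca{s} of higher rank were found by Villadsen \cite{Vil99}.
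For each $n\geq1$, he constructed a simple, unital AH-algebra $\mathcal{V}_n$, now called a Villadsen algebra of the second type, and proved that
\[
\sr(\mathcal{V}_n)=n+1, \qquad\text{and}\qquad n\leq\rr(\mathcal{V}_n)\leq n+1;
\]
see also \cite{Chr18}.
He also constructed a simple algebra $\mathcal{V}_\infty$ for which both ranks are infinite.
This settled which values the stable rank of a simple \ca{} can take.
The corresponding problem for the real rank was solved only up to an error of one, and we are not aware of a simple \ca{} whose real rank has been identified as a specific integer greater than one.

The building blocks of $\mathcal{V}_n$ are $k$-homogeneous algebras over spaces of dimension $2nk$.
By \eqref{eq:Homogeneous}, all but finitely many of them have real rank $n+1$.
We show that the real rank drops in the limit.

\begin{thmIntro}[\ref{prp:Villadsen}]
\label{thmA}
We have $\rr(\mathcal{V}_n)=n$ for every $n\geq1$.
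Hence, every number in $\{0,1,\ldots,\infty\}$ is the real rank of a simple, separable, unital AH-algebra.
\end{thmIntro}

The upper bound does not depend on the shape of the connecting maps.
It holds for limits of noncommutative cell complexes, a class of subhomogeneous algebras that includes the homogeneous algebras over finite simplicial complexes.
Following Toms \cite{Tom06}, we measure the size of such a building block $B$ by its dimension-rank ratio $\drr(B)$; see Definition~\ref{dfn:Cell}.

\begin{thmIntro}[\ref{prp:Upper}]
\label{thmB}
Let $A=\varinjlim B_i$ be a simple inductive limit of noncommutative cell complexes with unital connecting maps.
Let $n\geq1$ be an integer such that $\liminf_i\drr(B_i)\leq 2n$.
Then
\[
\rr(A)\leq n, \qquad\text{and}\qquad \sr(A)\leq n+1.
\]
\end{thmIntro}

The point of the theorem is that equality is allowed in the hypothesis.
In that case, a dimension count in the building blocks only gives $\rr(A)\leq n+1$ and $\sr(A)\leq n+2$.

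We complement this with a lower bound that improves on Villadsen's.
In Paragraph~\ref{pgr:Construction}, we run his construction with an arbitrary real parameter $\rho>0$ in place of~$n$.
The two bounds then agree for every unital algebra in the stable isomorphism class, which shows in particular that Theorem~\ref{thmB} is optimal.

\begin{thmIntro}[\ref{prp:Corners}]
\label{thmC}
Let $A$ be a Villadsen algebra with parameter $\rho>0$, let $\tau$ be a tracial state on $A$, and let $p\in A\otimes\Cpct$ be a nonzero projection.
Then
\[
\rr\big(p(A\otimes\Cpct)p\big)=\left\lceil\frac{\rho}{\tau(p)}\right\rceil,
\qquad\text{and}\qquad
\sr\big(p(A\otimes\Cpct)p\big)=\left\lceil\frac{\rho}{\tau(p)}\right\rceil+1.
\]
\end{thmIntro}

\subsection*{Methods}

A tuple of matrices is unimodular if its entries have no common kernel vector.
Among the self-adjoint $(n+1)$-tuples in $M_k$, the non-unimodular ones form a set of codimension $2nk-n+1$.
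General position therefore allows us to perturb a family of tuples to a unimodular family over spaces of dimension up to $2nk-n$.
Villadsen's spaces miss this bound by $n$.

To go further, we use that in a simple limit, a non-unimodular tuple has a large approximate kernel at every point of a sufficiently late building block.
This observation also underlies \cite{DNNP92,BDR91}.
Our main step is to show that a large kernel forces the nearby unimodular tuples to carry the topology of \emph{all} unimodular tuples in a range beyond that of general position.
If the approximate kernel has dimension $N$, then we gain $2N-1$ dimensions; see Proposition~\ref{prp:Connected}.
The proof resolves the set of non-unimodular tuples and applies Alexander duality, in the manner of Vassiliev's work on discriminants \cite{Vas92}.

Now, the constant family $(1,0,\ldots,0)$ is unimodular over every space.
Using the connectivity estimate, we deform it cell by cell, through unimodular families, until it is close to the given family.
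Since $N$ grows linearly with $k$, this proves Theorem~\ref{thmB}.

The lower bound is based on Villadsen's Euler class obstruction \cite{Vil99}.
We improve it by letting the kernel vector vary, so that most of the equations coming from the first entry of the tuple can be solved explicitly; see Proposition~\ref{prp:Lower}.

\subsection*{Conventions}

We write $\Cpct$ for the compact operators on $\ell^2(\mathbb{N})$, and we extend tracial states to $A\otimes\Cpct$ without normalizing.
Inner products are linear in the first variable, and eigenvalues are counted with multiplicity.
Homology and cohomology have integer coefficients.

In order to treat both ranks at once, we let $\FF$ stand for $\RR$ or $\CC$.
Given a \ca{}~$A$, we write $A_\RR$ for its self-adjoint part, and we set $A_\CC:=A$.

%==========================================================================================
\section{Preliminaries on ranks and cell complexes}

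In this section, we fix notation for unimodular tuples and for the building blocks that we consider.

Let $A$ be a unital \ca.
For $a=(a_1,\ldots,a_s)\in A^s$, we set
\[
h_a:=\sum_{j=1}^s a_j^*a_j, \qquad\text{and}\qquad \|a\|:=\|h_a\|^{1/2}.
\]
This is the norm of $a$ as a column matrix, so $*$-homomorphisms are contractive for it.
The tuple $a$ is \emph{unimodular} if $h_a$ is invertible.

\begin{dfn}[{\cite{BroPed91,Rie83}}]
The \emph{real rank} $\rr(A)$ is the least $n\geq0$ such that the unimodular tuples are dense in $A_\RR^{n+1}$.
The \emph{stable rank} $\sr(A)$ is the least $s\geq1$ such that the unimodular tuples are dense in $A_\CC^{s}$.
Either rank is $\infty$ if no such number exists.
\end{dfn}

If the unimodular tuples are dense in $A_\FF^s$, then the same holds in $A_\FF^{s+1}$.
Thus, failure of density in $A_\RR^s$ gives $\rr(A)\geq s$, and failure of density in $A_\CC^s$ gives $\sr(A)\geq s+1$.

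We use the terminology of \cite{ENST20}.
We write $D^d$ for the closed $d$-ball, with $\partial D^0=\emptyset$.

\begin{dfn}
\label{dfn:Cell}
A \emph{noncommutative cell complex} is a \ca{} $B=B^{(L)}$ obtained from $B^{(0)}=\{0\}$ by finitely many pullbacks
\[
B^{(l)}=\big\{(b,f)\in B^{(l-1)}\oplus C(D^{d_l},M_{k_l}) : \varphi_l(b)=f|_{\partial D^{d_l}}\big\}
\]
along unital $*$-homomorphisms $\varphi_l\colon B^{(l-1)}\to C(\partial D^{d_l},M_{k_l})$.
For $d_l=0$, this is the direct sum with $M_{k_l}$.

We say that the $l$-th \emph{cell} has \emph{dimension} $d_l$ and \emph{rank} $k_l$.
Each $x\in D^{d_l}$ gives a unital \emph{evaluation} $\pi_{l,x}\colon B\to M_{k_l}$.
The \emph{dimension-rank ratio} of $B$, with its given cell structure, is
\[
\drr(B):=\max_l\frac{d_l}{k_l}.
\]
\end{dfn}

\begin{exa}
\label{exa:Homogeneous}
Let $E$ be a Hermitian vector bundle of rank $k$ over a finite simplicial complex~$X$.
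Attaching one simplex at a time, and trivializing $E$ over each closed simplex, we see that the section algebra $\Gamma(\End E)$ is a noncommutative cell complex with dimension-rank ratio $\dim(X)/k$.
\end{exa}

%==========================================================================================
\section{Unimodular tuples of matrices}
\label{sec:Matrices}

In this section, we compare the space of all unimodular tuples of matrices with the space of those that are close to a given tuple.
We first express the homology of both spaces through a resolution (Lemma~\ref{prp:Duality}), and then identify the resolution with a projective space (Lemma~\ref{prp:Projective}).
This leads to the connectivity estimate in Proposition~\ref{prp:Connected}.

\begin{pgr}
\label{pgr:Setting}
Fix $n\geq1$ and $k\geq3$, and set $s:=n+1$.
We consider the real vector space $T:=(M_k)_\FF^s$, whose dimension we denote by $M$, and the closed subset
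\[
\Sigma:=\big\{b\in T : \ker(b_1)\cap\ldots\cap\ker(b_s)\neq\{0\}\big\}
\]
of non-unimodular tuples.
Set
\[
\widetilde{\Sigma}:=\big\{(b,L)\in T\times\CP^{k-1} : b_1L=\ldots=b_sL=\{0\}\big\}.
\]
The first projection is a proper surjection $\widetilde{\Sigma}\to\Sigma$.
The second projection makes $\widetilde{\Sigma}$ a real vector bundle over $\CP^{k-1}$.
In particular, $\widetilde{\Sigma}$ is a simply connected manifold, and we fix an orientation on it.

Let $\Sigma_2\subseteq\Sigma$ be the closed set of tuples whose common kernel has dimension at least two, and let $\widetilde{\Sigma}_2\subseteq\widetilde{\Sigma}$ be its preimage.
The first projection restricts to a homeomorphism from $\widetilde{\Sigma}\setminus\widetilde{\Sigma}_2$ onto $\Sigma\setminus\Sigma_2$.

The matrices that vanish on a given $l$-dimensional subspace have real codimension $2kl-l^2$ in $(M_k)_\RR$, and real codimension $2kl$ in $(M_k)_\CC$.
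Hence $\dim(\widetilde{\Sigma})=M-c$, where
\[
c=\begin{cases}
s(2k-1)-2(k-1)=2nk-n+1, & \text{if }\FF=\RR,\\
2sk-2(k-1)=2nk+2, & \text{if }\FF=\CC.
\end{cases}
\]
The pairs consisting of a line and a plane containing it form a manifold of dimension $4k-6$.
The semialgebraic sets $\Sigma_2$ and $\widetilde{\Sigma}_2$ are projections of the vector bundle over this manifold whose fibers consist of the tuples that vanish on the plane.
They therefore have dimension at most $M-c_2$, where
\[
c_2=\begin{cases}
s(4k-4)-(4k-6)=4n(k-1)+2, & \text{if }\FF=\RR,\\
4sk-(4k-6)=4nk+6, & \text{if }\FF=\CC.
\end{cases}
\]
In both cases, we have
\begin{equation}
\label{eq:Codim}
c\geq 2nk-n+1, \qquad\text{and}\qquad c_2\geq 4n(k-1)+2.
\end{equation}

For an open set $O\subseteq T$, we let $\widetilde{\Sigma}_O$ denote the open subset of $\widetilde{\Sigma}$ consisting of the pairs $(b,L)$ with $b\in O$.
\end{pgr}

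\begin{lma}
\label{prp:Duality}
For open sets $O\subseteq T$ and $i\leq c_2-2$, there are isomorphisms
\[
H_i(O,O\setminus\Sigma)\cong H_{i-c}(\widetilde{\Sigma}_O)
\]
that are natural with respect to inclusions of open sets.
\end{lma}
\begin{proof}
We use Poincar\'e--Lefschetz duality: if $Y$ is a closed subset of an oriented $m$-manifold $W$, then $H_i(W,W\setminus Y)\cong H_c^{m-i}(Y)$, where $H_c^*$ is sheaf cohomology with compact supports.
Under this isomorphism, the map induced by the inclusion of an open subset of $W$ corresponds to extension by zero; see \cite[Section~V.9]{Bre97}.
We obtain
\[
H_i(O,O\setminus\Sigma)\cong H_c^{M-i}(\Sigma\cap O),
\qquad\text{and}\qquad
H_{i-c}(\widetilde{\Sigma}_O)\cong H_c^{M-i}(\widetilde{\Sigma}_O).
\]

The space $(\Sigma\setminus\Sigma_2)\cap O$ is an open subset of both $\Sigma\cap O$ and $\widetilde{\Sigma}_O$.
Its complements have dimension at most $M-c_2$, so their compactly supported cohomology vanishes above this degree.
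We have $M-i\geq M-c_2+2$.
By the long exact sequences, extension by zero therefore gives isomorphisms
\[
H_c^{M-i}(\Sigma\cap O)
\xleftarrow{\ \cong\ } H_c^{M-i}\big((\Sigma\setminus\Sigma_2)\cap O\big)
\xrightarrow{\ \cong\ } H_c^{M-i}(\widetilde{\Sigma}_O).
\]
All of these maps are natural in $O$.
\end{proof}

For $a\in T$ and $R>0$, we consider the open, convex set
\[
O_R(a):=\big\{b\in T : \|b-a\|<R\big\}.
\]

\begin{lma}
\label{prp:Projective}
Let $a\in T$ and $R>0$, and set $O:=O_R(a)$.
Assume that $h_a$ has exactly $N\geq1$ eigenvalues less than $R^2$.
Then the inclusion $\widetilde{\Sigma}_O\to\widetilde{\Sigma}$ is homotopy equivalent to a linear inclusion $\CP^{N-1}\to\CP^{k-1}$.
\end{lma}
\begin{proof}
Let $K$ denote the image of $\widetilde{\Sigma}_O$ in $\CP^{k-1}$.

\smallskip

Claim: \emph{For a unit vector $\xi$, we have $\CC\xi\in K$ if and only if $\langle h_a\xi,\xi\rangle<R^2$.}

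If $b\in O$ and $b_j\xi=0$ for all $j$, then
\[
\langle h_a\xi,\xi\rangle=\sum_j\|(a_j-b_j)\xi\|^2\leq\|a-b\|^2<R^2.
\]
For the converse, it suffices to find $v\in T$ such that $v_j\xi=a_j\xi$ and $\|v_j\|=\|a_j\xi\|$ for all~$j$.
Indeed, the tuple $b:=a-v$ then vanishes on $\xi$, and $\|v\|^2\leq\sum_j\|a_j\xi\|^2=\langle h_a\xi,\xi\rangle$.

If $\FF=\CC$, we take $v_j:=a_j\xi\xi^*$.
Let $\FF=\RR$.
If $a_j\xi=0$, we take $v_j:=0$.
Otherwise, set $\eta:=a_j\xi/\|a_j\xi\|$.
Since $\langle\eta,\xi\rangle$ is real, there is a self-adjoint unitary $u$ with $u\xi=\eta$, namely the identity if $\eta=\xi$, and the reflection in $(\xi-\eta)^\perp$ otherwise.
We take $v_j:=\|a_j\xi\|u$.
This proves the claim.

\smallskip

The set $\widetilde{\Sigma}_O$ is open in the vector bundle $\widetilde{\Sigma}$, and its fibers over $K$ are nonempty and convex.
A partition of unity gives a section over $K$, and $\widetilde{\Sigma}_O$ deformation retracts linearly onto this section.
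Thus, the projections $\widetilde{\Sigma}_O\to K$ and $\widetilde{\Sigma}\to\CP^{k-1}$ are homotopy equivalences, and they commute with the inclusions.

Finally, let $E_-\subseteq\CC^k$ be the span of the eigenvectors of $h_a$ with eigenvalue less than~$R^2$.
By the claim, $K$ consists of the lines on which the form of $h_a-R^2$ is negative.
Every such line has a nonzero component in $E_-$, and it stays in $K$ when its component in $E_-^\perp$ is scaled down to zero.
Hence $K$ deformation retracts onto the projective space of $E_-$.
\end{proof}

Recall that a pair of spaces $(Y,Y')$ is \emph{$q$-connected} if, for each $l\leq q$, every map $(D^l,\partial D^l)\to(Y,Y')$ is homotopic relative to $\partial D^l$ to a map into $Y'$.

\begin{prp}
\label{prp:Connected}
Let $a\in T$, let $R>0$, and let $1\leq N\leq k-2$.
Assume that $h_a$ has at least $N$ eigenvalues less than $R^2$.
Then the pair $(T\setminus\Sigma,O_R(a)\setminus\Sigma)$ is $q$-connected for
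\[
q:=2nk+2N-n-1.
\]
\end{prp}
\begin{proof}
Set $O:=O_R(a)$, and let $j\leq q$.
We have $2N\leq 2k-4\leq n(2k-3)$.
Together with \eqref{eq:Codim}, this gives
\[
j+1\leq 4n(k-1)\leq c_2-2,
\qquad\text{and}\qquad
j+1-c\leq 2N-1.
\]
Since $O$ and $T$ are contractible, the first inequality and Lemma~\ref{prp:Duality} identify the map $\widetilde{H}_j(O\setminus\Sigma)\to\widetilde{H}_j(T\setminus\Sigma)$ with
\[
H_{j+1-c}(\widetilde{\Sigma}_O)\to H_{j+1-c}(\widetilde{\Sigma}).
\]
By Lemma~\ref{prp:Projective}, this is the map induced by a linear inclusion $\CP^{N'-1}\to\CP^{k-1}$ with $N'\geq N$.
It is an isomorphism by the second inequality.
It follows that $H_j(T\setminus\Sigma,O\setminus\Sigma)=0$ for all $j\leq q$.

The closed set $\Sigma$ is the smooth image of a manifold of dimension $M-c$, and $c\geq3$.
By transversality, $O\setminus\Sigma$ and $T\setminus\Sigma$ are nonempty, connected and simply connected.
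The result now follows from the relative Hurewicz theorem \cite[Theorem~4.32]{Hat02}.
\end{proof}

%==========================================================================================
\section{Real rank of limits of cell complexes}
\label{sec:Upper}

In this section, we turn the connectivity estimate into an approximation result, first for a single cell (Lemma~\ref{prp:OneCell}) and then for a cell complex (Proposition~\ref{prp:Distance}).
We deduce the upper bound for simple limits in Theorem~\ref{prp:Upper}.

\begin{lma}
\label{prp:OneCell}
Retain the notation from Paragraph~\ref{pgr:Setting}.
Let $1\leq N\leq k-2$, let $0\leq d\leq 2nk+2N-n-1$, and let $0<R<R'$.
Let
\[
a\colon D^d\to T,
\qquad\text{and}\qquad
u\colon \big(D^d\times\{0\}\big)\cup\big(\partial D^d\times[0,1]\big)\to T\setminus\Sigma
\]
be continuous maps.
Assume that $h_{a(x)}$ has at least $N$ eigenvalues less than $R^2$ for every $x\in D^d$, and that $\|u(x,1)-a(x)\|<R$ for every $x\in\partial D^d$.

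Then $u$ extends to a continuous map $D^d\times[0,1]\to T\setminus\Sigma$ such that
\[
\|u(x,1)-a(x)\|<R' \quad\text{for every } x\in D^d.
\]
\end{lma}
\begin{proof}
Set $\gamma:=(R'-R)/(2d+2)$.
Choose a triangulation of $D^d$ in which $\partial D^d$ is a subcomplex, and which is so fine that $\|a(x)-a(y)\|<\gamma$ whenever $x$ and $y$ lie in a common simplex.
By induction over $l$, we extend $u$ to $\sigma\times[0,1]$ for every $l$-simplex~$\sigma$ such that
\begin{equation}
\label{eq:Skeleton}
\|u(x,1)-a(x)\|<R+(2l+2)\gamma \quad\text{for } x\in\sigma.
\end{equation}
For simplices in $\partial D^d$, there is nothing to do.

Let $\sigma$ be an $l$-simplex not contained in $\partial D^d$.
Pick $y\in\sigma$, and set
\[
O:=O_{R+(2l+1)\gamma}\big(a(y)\big).
\]
The map $u$ is already defined on the $l$-ball $(\sigma\times\{0\})\cup(\partial\sigma\times[0,1])$.
By the induction hypothesis, it sends the boundary $\partial\sigma\times\{1\}$ of this ball into $O\setminus\Sigma$.
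Since $l\leq d$, Proposition~\ref{prp:Connected} gives an extension $\sigma\times[0,1]\to T\setminus\Sigma$ that sends $\sigma\times\{1\}$ into $O\setminus\Sigma$.
This extension satisfies \eqref{eq:Skeleton}.
\end{proof}

\begin{prp}
\label{prp:Distance}
Let $B$ be a noncommutative cell complex with cells of dimension~$d_l$ and rank~$k_l$, for $l=1,\ldots,L$.
Let $n\geq1$, let $a\in B_\FF^{n+1}$, and let $\varepsilon>0$.
Assume that for each $l$ there is an integer $N_l$ such that:
\begin{enumerate}
\item
$1\leq N_l\leq k_l-2$ and $d_l\leq 2nk_l+2N_l-n-1$;
\item
$\pi_{l,x}(h_a)$ has at least $N_l$ eigenvalues less than $\varepsilon^2$, for every $x\in D^{d_l}$.
\end{enumerate}
Then there is a unimodular tuple $b\in B_\FF^{n+1}$ with $\|b-a\|<2\varepsilon$.
\end{prp}
\begin{proof}
Choose $\varepsilon=R_0<R_1<\ldots<R_L=2\varepsilon$, and let $a^{(l)}$ denote the image of $a$ in $(B^{(l)})^{n+1}$.
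By induction over $l$, we construct a continuous path $(u^{(l)}_t)_{t\in[0,1]}$ of unimodular tuples in $(B^{(l)})_\FF^{n+1}$ such that
\[
u^{(l)}_0=(1,0,\ldots,0),
\qquad\text{and}\qquad
\|u^{(l)}_1-a^{(l)}\|<R_l.
\]
For $l=0$, the algebra is zero and there is nothing to construct.

Given $u^{(l-1)}$, we set $u(x,0):=(1,0,\ldots,0)$ for $x\in D^{d_l}$, and
\[
u(x,t):=\varphi_l\big(u^{(l-1)}_t\big)(x) \quad\text{for } x\in\partial D^{d_l} \text{ and } t\in[0,1].
\]
Since $\varphi_l$ is unital, the two definitions are compatible, and $u$ takes unimodular values.
Since $\varphi_l$ is contractive, we have $\|u(x,1)-\pi_{l,x}(a)\|<R_{l-1}$ for $x\in\partial D^{d_l}$.
We apply Lemma~\ref{prp:OneCell} to $x\mapsto\pi_{l,x}(a)$ and $u$, with $R=R_{l-1}$ and $R'=R_l$.

The resulting extension defines tuples
\[
u^{(l)}_t:=\big(u^{(l-1)}_t,u(\,\cdot\,,t)\big)\in(B^{(l)})_\FF^{n+1}.
\]
They are unimodular because both components are, and the norm of a tuple in the pullback is the maximum of the norms of its components.
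This completes the induction, and $b:=u^{(L)}_1$ has the required properties.
\end{proof}

\begin{thm}
\label{prp:Upper}
Let $A=\varinjlim B_i$ be a simple inductive limit of noncommutative cell complexes with unital connecting maps.
Let $n\geq1$ be an integer such that $\liminf_i\drr(B_i)\leq 2n$.
Then $\rr(A)\leq n$ and $\sr(A)\leq n+1$.
\end{thm}
\begin{proof}
We may assume that $A$ is infinite-dimensional.
We use the same symbol for an element of $B_i$ and for its images in the later algebras.

\smallskip

\textbf{Claim 1:} \emph{Let $e\in B_i$ be a positive element with nonzero image in $A$.
Then there is $m\geq3$ such that, for all sufficiently large $j$, we have $\rank\pi(e)\geq k/m$ for every evaluation $\pi\colon B_j\to M_k$.}

Since $A$ is simple and unital, there are $m\geq3$ and $r_1,\ldots,r_m\in A$ such that $\sum_{t}r_t^*er_t=1$.
Approximating the $r_t$, we obtain elements $r_t'$ in some $B_j$ for which $\sum_t(r_t')^*er_t'$ is invertible in $B_j$, and hence in all later algebras.
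Applying $\pi$ and comparing ranks, we get $k\leq m\rank\pi(e)$.

\smallskip

\textbf{Claim 2:} \emph{The smallest rank of a cell of $B_j$ tends to infinity with $j$.}

Let $K\geq1$.
The algebra $A$ contains a self-adjoint element with infinite spectrum.
Thus, some $B_i$ contains a self-adjoint element whose image in $A$ has at least $K$ points in its spectrum.
Functional calculus gives $K$ pairwise orthogonal, positive elements in $B_i$ with nonzero images in $A$.
By Claim~1, they are nonzero in every evaluation of $B_j$ once $j$ is large, and then every cell of $B_j$ has rank at least $K$.

\smallskip

We now show that the unimodular tuples are dense in $A_\FF^{n+1}$.
It suffices to approximate a tuple $a\in(B_i)_\FF^{n+1}$ whose image in $A$ is not unimodular.
Let $\varepsilon>0$.
Since $h_a$ is not invertible in $A$, the element $e:=(\varepsilon^2-h_a)_+$ has nonzero image in~$A$.
Let $m$ be as in Claim~1.
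Using Claim~2 and the assumption, we choose $j\geq i$ such that the conclusion of Claim~1 holds, and such that every cell of $B_j$, of dimension $d$ and rank $k$, satisfies
\[
k\geq m(n+1),
\qquad\text{and}\qquad
d\leq 2nk+\frac{k}{m}.
\]

For such a cell, set $N:=\lceil k/m\rceil$.
Since $m\geq3$ and $k\geq6$, we have $1\leq N\leq k-2$.
Since $N\geq k/m\geq n+1$, we also have
\[
d\leq 2nk+N\leq 2nk+2N-n-1.
\]
For every evaluation $\pi$ in this cell, the number of eigenvalues of $\pi(h_a)$ less than $\varepsilon^2$ equals $\rank\pi(e)$, which is at least $N$.
By Proposition~\ref{prp:Distance}, there is a unimodular tuple in $(B_j)_\FF^{n+1}$ within $2\varepsilon$ of $a$.
Its image in $A$ is the required approximation.
\end{proof}

\begin{rmk}
Simplicity cannot be omitted from Theorem~\ref{prp:Upper}: by \eqref{eq:Homogeneous}, the algebra $C([0,1]^{2nk},M_k)$ has real rank $n+1$ whenever $2k-1\geq n$.
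\end{rmk}

%==========================================================================================
\section{Villadsen algebras of the second type}
\label{sec:Villadsen}

In this section, we recall Villadsen's construction, with the growth rate of the dimension as a free parameter.
We prove a lower bound for the ranks of corners in Proposition~\ref{prp:Lower}.
Combined with Theorem~\ref{prp:Upper}, it gives the exact values in Theorem~\ref{prp:Corners}.

\begin{pgr}
\label{pgr:Construction}
Fix a real number $\rho>0$, an integer $d\geq0$, and integers $m_1,m_2,\ldots\geq1$.
Set $k_0:=1$ and $X_0:=[0,1]^d$, and for $i\geq1$ set
\[
k_i:=(1+m_i)k_{i-1},\qquad
c_i:=\lceil\rho(k_i-k_{i-1})\rceil,\qquad
X_i:=X_{i-1}\times\CP^{c_i}.
\]
Each $X_i$ is a compact, connected, triangulable manifold, possibly with boundary, and
\begin{equation}
\label{eq:DimX}
2\rho(k_i-1)\leq\dim(X_i)\leq 2\rho k_i+2i+d.
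\end{equation}

Let $\zeta_i$ denote the tautological line bundle over $\CP^{c_i}$.
We suppress pullbacks along coordinate projections from the notation.
Choose points $y_{i,1},\ldots,y_{i,m_i}\in X_{i-1}$.
Starting with the trivial line bundle $E_0$ over $X_0$, we define a bundle $E_i$ of rank $k_i$ over $X_i$ by
\[
E_i:=E_{i-1}\oplus\bigoplus_{t=1}^{m_i}\big((E_{i-1})_{y_{i,t}}\otimes\zeta_i\big).
\]
Set $A_i:=\Gamma(\End E_i)$, and consider the unital, injective $*$-homomorphisms
\begin{equation}
\label{eq:Connecting}
A_{i-1}\to A_i,\qquad
f\mapsto f\oplus\bigoplus_{t=1}^{m_i}\big(f(y_{i,t})\otimes1_{\zeta_i}\big).
\end{equation}

We choose the points such that, for each $i$, the images in $X_i$ of the points $y_{j,t}$ with $j>i$ are dense.
Then every nonzero element of $A_i$ has a nowhere vanishing image in some $A_j$, and so $A:=\varinjlim A_i$ is simple.
We call $A$ a \emph{Villadsen algebra with parameter $\rho$}.

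The algebra $\mathcal{V}_n$ from \cite{Vil99} is obtained for $\rho=n$ and $m_i=i$, with $X_0$ the product of $n$ discs, so that $d=2n$.
In this case, $k_i=(i+1)!$ and $\dim(X_i)=2nk_i$.
\end{pgr}

\begin{pgr}
\label{pgr:Corner}
Let $A$ be a Villadsen algebra with a tracial state $\tau$, and let $p\in A\otimes\Cpct$ be a nonzero projection.
Up to Murray--von Neumann equivalence, $p$ belongs to a matrix algebra over some $A_{i_0}$.
For $i\geq i_0$, it then determines a vector bundle $F_i$ over $X_i$, and
\[
\rank(F_i)=\tau(p)k_i,
\qquad
F_{i+1}=F_i\oplus\bigoplus_{t=1}^{m_{i+1}}\big((F_i)_{y_{i+1,t}}\otimes\zeta_{i+1}\big).
\]
The corner $p(A\otimes\Cpct)p$ is the inductive limit of the algebras $B_i:=\Gamma(\End F_i)$, with injective connecting maps given by the formula in \eqref{eq:Connecting}.

Let $i_0\leq i<j$, and set
\[
\mu_l:=\frac{k_l-k_{l-1}}{k_i} \quad\text{for } i<l\leq j.
\]
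Since the $\zeta_l$ are line bundles, each evaluation of $B_{l-1}$ restricts on $B_i$ to a direct sum of $k_{l-1}/k_i$ evaluations.
We therefore have
\begin{equation}
\label{eq:Composite}
F_j=F_i\oplus\bigoplus_{l=i+1}^j(G_l\otimes\zeta_l),
\qquad\text{with } f\in B_i \text{ acting as }
f\oplus\bigoplus_{l=i+1}^j\big(\psi_l(f)\otimes1_{\zeta_l}\big).
\end{equation}
Here, $G_l$ is a Hilbert space of dimension $\mu_l\rank(F_i)$, and $\psi_l\colon B_i\to\End(G_l)$ is a direct sum of $\mu_l$ evaluations.
\end{pgr}

The next lemma is a form of the obstruction used in \cite{Vil99}.

\begin{lma}
\label{prp:Euler}
Let $D$ be the closed unit ball in a finite-dimensional Euclidean space~$P$.
Let $Z=\prod_l\CP^{c_l}$ be a finite product, and let $W=\bigoplus_l\zeta_l^{\oplus w_l}$, with $w_l\leq c_l$ for all~$l$.
Let $(f,g)$ be a continuous section of $P\oplus W$ over $D\times Z$ such that $\|f(x,z)-x\|<1$ for all $(x,z)\in\partial D\times Z$.
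Then $(f,g)$ has a zero.
\end{lma}
\begin{proof}
The section has no zeros on $\partial D\times Z$.
Pulling back the Thom class along it, we obtain a class in $H^*(D\times Z,\partial D\times Z)$, which vanishes if the section has no zeros at all.
The linear homotopy from $(f,g)$ to the section $(x,z)\mapsto(x,0)$ has no zeros on $\partial D\times Z$, so it does not change this class.
Since Thom classes are multiplicative, the class is the cross product of a generator of $H^{\dim P}(D,\partial D)$ with the Euler class $e(W)$; see \cite[Sections~9 and~14]{MilSta74}.

We have $e(W)=\prod_l e(\zeta_l)^{w_l}$, and $H^*(Z)$ is the polynomial ring in the $e(\zeta_l)$ modulo the relations $e(\zeta_l)^{c_l+1}=0$.
Thus $e(W)\neq0$, and the cross product is nonzero by the K\"unneth formula.
\end{proof}

\begin{prp}
\label{prp:Lower}
Let $A$ be a Villadsen algebra with parameter $\rho$, let $\tau$ be a tracial state on $A$, and let $B=p(A\otimes\Cpct)p$ for a nonzero projection $p\in A\otimes\Cpct$.
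Let $s\geq1$ be an integer with $(s-1)\tau(p)<\rho$.
Then the unimodular tuples are not dense in $B_\FF^s$.
\end{prp}
\begin{proof}
We use the notation from Paragraph~\ref{pgr:Corner}.
Since $k_i\to\infty$, we can choose $i\geq i_0$ such that $r:=\rank(F_i)=\tau(p)k_i$ satisfies
\begin{equation}
\label{eq:Room}
(s-1)r+1\leq\rho(k_i-1).
\end{equation}

\smallskip

\textbf{Step 1:} \emph{We define a tuple $a\in(B_i)_\FF^s$.}

Consider the Euclidean space
\[
P:=\FF^s\oplus(\CC^{r-1})^{s-1},
\]
whose elements we write as $x=(t_1,\ldots,t_s,v_2,\ldots,v_s)$.
Its real dimension is at most $2(s-1)r+2$, and hence at most $\dim(X_i)$ by \eqref{eq:Room} and \eqref{eq:DimX}.
We may therefore identify the closed unit ball $D\subseteq P$ with a subset of an open set $U\subseteq X_i$ over which $F_i$ is trivial.
Write $F_i|_U=\CC\theta\oplus\CC^{r-1}$, where $\theta$ is a section of unit length.
For $x\in D$, we set
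\[
a_1(x):=\begin{pmatrix}t_1&0\\0&1\end{pmatrix},
\qquad\text{and}\qquad
a_\nu(x):=\begin{pmatrix}t_\nu&v_\nu^*\\v_\nu&0\end{pmatrix}
\quad\text{for } \nu=2,\ldots,s.
\]

We extend $a_2,\ldots,a_s$ to elements of $(B_i)_\FF$ of norm at most $2$.
To extend $a_1$, we extend $t_1$ to an $\FF$-valued, continuous function of modulus at most $1$ that equals $1$ outside a compact subset of $U$.
We then use the same formula on $U$, and the identity elsewhere.
Thus, at every point of $X_i$, the operator $a_1$ is the identity on a reducing subspace of codimension one.

\smallskip

Set $\varepsilon:=1/(40s)$.
Let $j>i$, and let $b\in(B_j)_\FF^s$ satisfy $\|b_\nu-a_\nu\|<\varepsilon$ for all $\nu$.
We will show that $b$ is not unimodular.
This proves the proposition, since the connecting maps are isometric, and every unimodular tuple in $B_\FF^s$ is a limit of tuples that are unimodular in some~$B_j$.

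\smallskip

\textbf{Step 2:} \emph{We solve most of the equation $b_1\xi=0$.}

Set $Z:=\prod_{l=i+1}^j\CP^{c_l}$.
From now on, we work over $D\times Z\subseteq X_j$.
By the last sentence of Step~1, the spaces in \eqref{eq:Composite} split orthogonally as $G_l=G_l'\oplus G_l''$, where
\[
\dim(G_l')=(r-1)\mu_l,
\qquad
\dim(G_l'')=\mu_l,
\]
and where $G_l'$ is a reducing subspace on which $\psi_l(a_1)$ is the identity.
Set
\[
H':=\bigoplus_l(G_l'\otimes\zeta_l),
\qquad
H'':=\bigoplus_l(G_l''\otimes\zeta_l),
\qquad
H:=\CC^{r-1}\oplus H'.
\]
Then $F_j=\CC\theta\oplus H\oplus H''$, the subbundle $H$ reduces $a_1$, and $a_1$ is the identity on $H$.

Let $Q$ be the orthogonal projection onto $H$.
The endomorphism $Qb_1Q$ of $H$ is within $\varepsilon$ of the identity, and $\|Qb_1\theta\|\leq\varepsilon$.
Hence
\[
\eta:=-(Qb_1Q)^{-1}Qb_1\theta
\]
is a continuous section of $H$ with $\|\eta\|\leq2\varepsilon$.
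The section $\xi:=\theta+\eta$ satisfies
\[
Qb_1\xi=0,
\qquad
\langle\theta,\xi\rangle=1,
\qquad
\|\xi\|\leq2.
\]
For every $\nu$, we have
\begin{equation}
\label{eq:Close}
\|b_\nu\xi-a_\nu\theta\|\leq\varepsilon\|\xi\|+2\|\eta\|\leq6\varepsilon,
\qquad
\big|\langle b_\nu\xi,\xi\rangle-t_\nu\big|\leq6\varepsilon\|\xi\|+2\|\eta\|\leq16\varepsilon.
\end{equation}

\smallskip

\textbf{Step 3:} \emph{The remaining equations have a solution.}

Define $f\colon D\times Z\to P$ to have the following components:
the numbers $\langle b_\nu\xi,\xi\rangle$ for $\nu=1,\ldots,s$, and the $\CC^{r-1}$-components of $b_\nu\xi$ for $\nu=2,\ldots,s$.
The numbers belong to~$\FF$, since $b_\nu$ is self-adjoint when $\FF=\RR$.
By \eqref{eq:Close}, each of these $2s-1$ components differs from the corresponding component of $x$ by at most $16\varepsilon$.
Hence
\[
\|f(x,z)-x\|\leq32s\varepsilon<1.
\]

Let $g$ consist of the $H''$-component of $b_1\xi$, and of the $(H'\oplus H'')$-components of $b_2\xi,\ldots,b_s\xi$.
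This is a section of
\[
W:=H''\oplus(H'\oplus H'')^{\oplus(s-1)}\cong\bigoplus_l\zeta_l^{\oplus w_l},
\qquad\text{where } w_l=\big(1+(s-1)r\big)\mu_l.
\]
By \eqref{eq:Room}, we have
\[
w_l\leq\rho k_i\mu_l=\rho(k_l-k_{l-1})\leq c_l.
\]
Thus, by Lemma~\ref{prp:Euler}, there is a point of $D\times Z$ at which $f$ and $g$ vanish.

At this point, each $b_\nu\xi$ has zero components in $H$ and in $H''$, so $b_\nu\xi=\lambda_\nu\theta$ for a scalar $\lambda_\nu$.
Since $\langle\theta,\xi\rangle=1$, we get $\lambda_\nu=\langle b_\nu\xi,\xi\rangle=0$.
The nonzero vector $\xi$ therefore lies in the kernel of every $b_\nu$, and $b$ is not unimodular.
\end{proof}

\begin{thm}
\label{prp:Corners}
Let $A$ be a Villadsen algebra with parameter $\rho>0$, let $\tau$ be a tracial state on $A$, and let $B=p(A\otimes\Cpct)p$ for a nonzero projection $p\in A\otimes\Cpct$.
Then
\[
\rr(B)=\left\lceil\frac{\rho}{\tau(p)}\right\rceil,
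\qquad\text{and}\qquad
\sr(B)=\left\lceil\frac{\rho}{\tau(p)}\right\rceil+1.
\]
\end{thm}
\begin{proof}
Set $n:=\lceil\rho/\tau(p)\rceil$, so that $n\geq1$ and $(n-1)\tau(p)<\rho$.
Applying Proposition~\ref{prp:Lower} with $s=n$, we get $\rr(B)\geq n$ and $\sr(B)\geq n+1$.

The algebra $B$ is simple.
By Paragraph~\ref{pgr:Corner} and Example~\ref{exa:Homogeneous}, it is a unital inductive limit of noncommutative cell complexes $B_i$.
Using \eqref{eq:DimX} and $k_i\geq2^i$, we have
\[
\lim_i\drr(B_i)=\lim_i\frac{\dim(X_i)}{\tau(p)k_i}=\frac{2\rho}{\tau(p)}\leq2n.
\]
Theorem~\ref{prp:Upper} now gives $\rr(B)\leq n$ and $\sr(B)\leq n+1$.
\end{proof}

\begin{cor}
\label{prp:Villadsen}
For all $n,k\geq1$, we have $\rr(\mathcal{V}_n)=n$, and more generally
\[
\rr\big(M_k(\mathcal{V}_n)\big)=\left\lceil\frac{n}{k}\right\rceil.
\]
Every number in $\{0,1,\ldots,\infty\}$ is the real rank of a simple, separable, unital AH-algebra.
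\end{cor}
\begin{proof}
The formula is Theorem~\ref{prp:Corners} for $\rho=n$ and $\tau(p)=k$.
The value $0$ is attained by UHF-algebras, and the value $\infty$ by Villadsen's algebra $\mathcal{V}_\infty$ from \cite{Vil99}.
\end{proof}

\begin{exa}
All finite, nonzero values of the real rank already occur within one stable isomorphism class.
Indeed, $E_i$ contains a trivial line bundle, so $\mathcal{V}_1\otimes\Cpct$ contains projections of trace $r/k_i$ for all $r,i\geq1$.
These numbers are dense in $(0,\infty)$.
Given $n\geq1$, we can thus find a projection $p$ with $n-1<1/\tau(p)\leq n$, and then $p(\mathcal{V}_1\otimes\Cpct)p$ has real rank~$n$.
\end{exa}

\begin{rmk}
Theorem~\ref{prp:Corners} shows that the dimension $d$ of the initial cube has no effect on the ranks of the limit, although it does affect the building blocks.
For $\rho=n$, we have $\dim(X_i)=d+2n(k_i-1)$, and so for large $i$ the algebra $A_i$ has real rank $n$ if $d\leq n$, and real rank $n+1$ if $d>n$.
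Thus, if one only wants some simple algebra of real rank $n$, then one may take $d\leq n$ and use \eqref{eq:Homogeneous} in place of Theorem~\ref{prp:Upper}.
For Villadsen's own algebras, where $d=2n$, this shortcut is not available.
\end{rmk}

The algebras in Theorem~\ref{prp:Corners} all satisfy $\rr(B)=\sr(B)-1$.
This is not a general feature of simple \ca{s}: there are many with real rank and stable rank both equal to one, and a stably finite example with real rank zero and stable rank two was recently given in \cite{RR0SR2}.
It is conceivable, however, that one inequality survives.

\begin{qst}
Does every simple, unital \ca{} $A$ with $\sr(A)\geq2$ satisfy $\rr(A)\leq\sr(A)-1$?
\end{qst}

\end{document}
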